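\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,times}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\bigskip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Sharp high-dimensional stability of the Brunn-Minkowski inequality for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K,T\subset\RR^n$ be convex bodies with barycenters at the origin, with $K$ isotropic, such that $\Vol_n((K+T)/2)\le R\sqrt{\Vol_n(K)\Vol_n(T)}$. We show that their uniform measures satisfy
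$$ W_p(\mu_K,\mu_T)\le C\,p\,R^2\min\{1,\log R\}^{1/p}\qquad(p\ge2). $$
The bound is free of the dimension, and its order is optimal for all $p$ and $R$. We also find the optimal form, for all $n$ and $R$, of the theorem of Eldan and Klartag on the inertia forms of $K$ and $T$. Finally, we deduce from the centered logarithmic Brunn-Minkowski inequality that the best constant in the stability theorem of Figalli, Maggi and Pratelli has order $n^2$.
\end{abstract}

\section{Introduction}

Let $K,T\subset\RR^n$ be convex bodies, by which we mean non-empty, bounded, open convex sets. According to the Brunn-Minkowski inequality, the volume of $(K+T)/2$ is at least the geometric mean of the volumes of $K$ and $T$, with equality only for translates. This paper studies how far $T$ can be from a translate of $K$ when
\begin{equation}\label{hyp}
\Vol_n\left(\frac{K+T}{2}\right)\le R\sqrt{\Vol_n(K)\Vol_n(T)}
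\end{equation}
for a given $R\ge1$.

\medskip
Estimates for the symmetric difference, such as those of Figalli, Maggi and Pratelli \cite{FMP1,FMP2}, require $R-1$ to be smaller than a negative power of $n$. Eldan and Klartag \cite{EK} discovered that weaker forms of proximity survive when $R$ is a large constant, or even a small power of $n$. They considered two of them, the comparison of inertia forms and the transportation distance. Our aim is to determine the optimal estimate for both.

\medskip
Write $\mu_K$ for the uniform probability measure on $K$, and $b_K$ and $\Cov(K)$ for its barycenter and covariance matrix. The body is {\it centered} if $b_K=0$, and {\it isotropic} if moreover $\Cov(K)=Id$. Its {\it inertia form} is $p_K(x)=\langle\Cov(K)^{-1}x,x\rangle$.

\begin{theorem}\label{thm_inertia}
Let $K,T\subset\RR^n$ be convex bodies satisfying (\ref{hyp}). Then
\begin{equation}\label{inertia}
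\left|\frac{\int_Tp_K(x-b_T)\,d\mu_T(x)}{\int_Kp_K(x-b_K)\,d\mu_K(x)}-1\right|
\le C\left(\sqrt{\frac{\log R}{n}}+\frac{R^4-1}{n}\right),
\end{equation}
where $C>0$ is a universal constant. Up to the value of $C$, this is optimal for every $n\ge1$ and every $R\ge1$.
\end{theorem}

In \cite[Theorem 1.1]{EK} the right-hand side is $CR^{\alpha_2}/n^{\alpha_1}$, with exponents tied to the thin-shell problem. That problem has since been solved by Klartag and Lehec \cite{KL}. Inserting their theorem into the eigenvalue bounds of \cite[Section 4]{EK} gives $C(R/\sqrt n+R^4\log^C(2R)/n)$. Theorem \ref{thm_inertia} replaces the factor $R$ by $\sqrt{\log R}$, removes the logarithm from the second term, and vanishes in the equality case $R=1$.

\medskip
We turn to the transportation distance. For probability measures $\mu,\nu$ on $\RR^n$, let $W_p(\mu,\nu)$ be the infimum of $(\EE|X-Y|^p)^{1/p}$ over all pairs of random vectors with laws $\mu$ and $\nu$. Our main result is the following.

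\begin{theorem}\label{thm_wass}
Let $K,T\subset\RR^n$ be centered convex bodies satisfying (\ref{hyp}), with $K$ isotropic. Then for all $2\le p<\infty$,
\begin{equation}\label{wass}
W_p(\mu_K,\mu_T)\le C\,p\,R^2\min\{1,\log R\}^{1/p},
\end{equation}
where $C>0$ is a universal constant. Up to the value of $C$, this is the best dimension-free bound for every $p\ge2$ and $R\ge1$. For $p=2$ it is optimal in each dimension separately.
\end{theorem}

Thus when $R=5$, say, $K$ can be rearranged into $T$ by moving its points a bounded distance on average, although a typical point of $K$ has norm about $\sqrt n$. In comparison, \cite[Theorem 1.2]{EK} together with the optimal thin-shell bound gives $W_2\le CR^{5/2}n^{1/4}$. For unconditional bodies, \cite[Theorem 1.3]{EK} gives $W_2\le CR^{5/2}\log n$.\footnote{That bound is written with $(R-1)^{5/2}$ in place of $R^{5/2}$. The stretched cube in Section \ref{sec_examples} shows that this form requires $R$ to be bounded away from $1$.} Using stochastic localization, Eldan \cite{E} proved that most of $T$ lies in a Euclidean neighborhood of $K$, whose width is a power of $R$ times $n^{o(1)}$ in view of \cite{KL}. Markov's inequality and (\ref{wass}) show that the neighborhood of width $tR^2$ contains all of $T$ except for a proportion $Ce^{-ct}$.

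Since (\ref{wass}) does not involve $n$, it passes to log-concave densities and gives a dimension-free stability estimate for the Pr\'ekopa-Leindler inequality; see Corollary \ref{cor_PL}. The constants in the $L^1$-stability estimates of \cite{BD,FHT} depend on the dimension.

\medskip
The proof of Theorem \ref{thm_wass} uses the Kannan-Lov\'asz-Simonovits (KLS) conjecture, recently proved by Bizeul, Klartag and Lehec \cite{BKL} by means of a criterion of Song and Zhang; see also \cite{BK}. The idea of applying a Cheeger inequality to the Brenier map comes from \cite{FMP2} and from Cordero-Erausquin \cite{CE}. It bounds a transportation cost that grows only linearly at infinity, in terms of an isoperimetric deficit. We add two steps. The first passes from this cost to $W_p$ by discarding the points that travel far and redistributing their mass. The second moves from $K$ to $(K+T)/2$ through intermediate bodies, chosen so that the successive distances are dominated by a geometric series.

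\medskip
Our last result returns to the symmetric difference $K\triangle T$.

\begin{theorem}\label{thm_hull}
Let $K,T\subset\RR^n$ be centered convex bodies, and let $L$ be the convex hull of $K\cup T$. Then
\begin{equation}\label{hull}
\Vol_n(K+T)^{1/n}\ge\Vol_n(L)^{1/n}+\left(\frac{\Vol_n(K)\Vol_n(T)}{\Vol_n(L)}\right)^{1/n}.
\end{equation}
Consequently, if $K$ and $T$ have volume one and satisfy (\ref{hyp}), then
\begin{equation}\label{symdiff}
\Vol_n(K\triangle T)^2\le17\,n^2\,\big(R^{1/n}-1\big).
\end{equation}
The order $n^2$ is optimal, even if $T$ may be translated.
\end{theorem}

Up to a translation, (\ref{symdiff}) was proved in \cite{FMP1,FMP2} with a larger function of $n$. It was improved by Segal \cite{Seg} and by Kolesnikov and Milman \cite{KM}, whose bound has order $n^5$ given the KLS theorem. The order $n^2$ was conjectured by Harutyunyan \cite{H}. Segal had observed that it would follow from Dar's conjecture, which is (\ref{hull}) with $L$ replaced by the largest intersection of $K$ with a translate of $T$. Theorem \ref{thm_hull} is a short deduction from the centered logarithmic Brunn-Minkowski inequality of Liu, Sun and Xiong \cite{LSX}, which builds on the symmetric case \cite{OAI}, and its depth lies in those works. For symmetric bodies, a link between inequalities of this type and improved stability appears in \cite{KM}.

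\medskip
Section \ref{sec_back} collects two lower bounds for the volume of a Minkowski combination. Inequality (\ref{inertia}) is proved in Section \ref{sec_stein}, without the KLS theorem. Sections \ref{sec_deficit} and \ref{sec_interp} contain the proof of (\ref{wass}), and Section \ref{sec_hull} that of (\ref{hull}) and (\ref{symdiff}). All claims of optimality are verified in Section \ref{sec_examples}.

\medskip
The letters $c,C,C_1$ denote positive universal constants, where $c$ and $C$ need not be the same at each occurrence. We write $\|\cdot\|_{HS}$ and $\|\cdot\|_{OP}$ for the Hilbert-Schmidt and operator norms, and $A_+$ for the positive part of a number or of a symmetric matrix.

\section{Background about marginals and the Brenier map}\label{sec_back}

The arguments in this section are classical. For convex bodies $K,T\subset\RR^n$ and $0<t<1$ put
$$ R_t(K,T)=\frac{\Vol_n((1-t)K+tT)}{\Vol_n(K)^{1-t}\Vol_n(T)^t}. $$
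This ratio is unchanged when either body is translated, or when the same invertible linear map is applied to both. We start with an inequality of Bonnesen type.

\begin{lemma}\label{lem_marg}
Let $f,g$ be the densities of the orthogonal projections of $\mu_K,\mu_T$ to a $k$-dimensional subspace $E$, and let $\rho=\sup f/\sup g$. Then
$$ R_t(K,T)\ge\rho^{-t}\left((1-t)^k+t^k\rho\right). $$
\end{lemma}

\textbf{Proof:} For $z\in E$, let $h(z)$ be the $(n-k)$-dimensional volume of the section of $(1-t)K+tT$ by $z+E^\perp$, divided by $\Vol_n(K)^{1-t}\Vol_n(T)^t$. The Brunn-Minkowski inequality for the sections gives $h((1-t)x+ty)\ge f(x)^{1-t}g(y)^t$. For $0<r<1$ the sets $A_r=\{f>r\sup f\}$ and $B_r=\{g>r\sup g\}$ are non-empty, and
$$ \left\{h>r(\sup f)^{1-t}(\sup g)^t\right\}\supseteq(1-t)A_r+tB_r. $$
The set on the right has volume at least $(1-t)^k\Vol_k(A_r)+t^k\Vol_k(B_r)$. Integrating over $r$, we obtain
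$$ R_t(K,T)=\int_Eh\ge(\sup f)^{1-t}(\sup g)^t\left(\frac{(1-t)^k}{\sup f}+\frac{t^k}{\sup g}\right), $$
as required. \qed

The densities $f$ and $g$ are log-concave. We use the lemma only for $k=1,2$, where every log-concave probability density $f$ satisfies (see, e.g., \cite[Chapter 2]{BGVV})
\begin{equation}\label{supdet}
c\le\sup f\cdot\sqrt{\det\Cov(f)}\le C.
\end{equation}

\begin{corollary}\label{cor_top}
Assume (\ref{hyp}), and let $\lambda_1\ge\dots\ge\lambda_n>0$ be the eigenvalues of $\Cov(K)^{-1}\Cov(T)$. Then $\lambda_1\le CR^4$, and $\lambda_i\le CR^2$ for $i\ge2$.
\end{corollary}

\textbf{Proof:} We may assume that $K$ is isotropic. Apply Lemma \ref{lem_marg} with $t=1/2$ to the span of the first $k$ eigenvectors of $\Cov(T)$, where $k\le2$. It gives $\rho\le4^kR^2$, and so $\lambda_1\cdots\lambda_k\le CR^4$ by (\ref{supdet}). Finally, $\lambda_i^2\le\lambda_1\lambda_2$ for $i\ge2$. \qed

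The bound on $\lambda_1$ already appears in \cite[Section 2]{EK}. Next, by Brenier's theorem (see \cite{V}) there is a convex, Lipschitz function $\varphi$ on $\RR^n$ whose gradient pushes $\mu_K$ forward to $\mu_T$. By Caffarelli's regularity theory \cite{Caf}, the {\it Brenier map} $\nabla\varphi$ is a smooth diffeomorphism from $K$ onto $T$, with $\det\nabla^2\varphi=\Vol_n(T)/\Vol_n(K)$.

\begin{lemma}\label{lem_brenier}
Let $\kappa_1(x),\dots,\kappa_n(x)>0$ be the eigenvalues of $\nabla^2\varphi(x)$. Then
$$ \int_K\sum_{i=1}^n\big[\log(1-t+t\kappa_i)-t\log\kappa_i\big]\,d\mu_K\le\log R_t(K,T), $$
and each summand is non-negative.
\end{lemma}

\textbf{Proof:} The map $(1-t)x+t\nabla\varphi(x)$ is the gradient of a strictly convex function, so it sends $K$ injectively into $(1-t)K+tT$. Therefore
$$ R_t(K,T)\ge\int_K\frac{\det((1-t)Id+t\nabla^2\varphi)}{(\det\nabla^2\varphi)^t}\,d\mu_K. $$
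Both assertions now follow from the concavity of the logarithm. \qed

\section{Deriving the inertia estimate from a Stein kernel}\label{sec_stein}

Here we prove (\ref{inertia}). For $t=1/2$ the integrand in Lemma \ref{lem_brenier} grows only logarithmically, and so it does not control the $L^2$-norm of $Id-\nabla^2\varphi$. It does control the positive part of this matrix. Our observation is that the positive part suffices, provided that we integrate by parts against a positive-definite Stein kernel.

\medskip
The kernel in the next lemma is due to Fathi \cite{F}. The bound on its norm comes from the argument of Chen and Klartag \cite{CK}, in the anisotropic form of Bizeul \cite{Biz} and Letwin \cite{Let}. We include a proof for completeness.

\begin{lemma}\label{lem_stein}
Let $T\subset\RR^n$ be a centered convex body. There is a bounded field $\tau$ of positive-definite matrices on $T$ such that
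\begin{equation}\label{stein}
\int_T\langle x,w(x)\rangle\,d\mu_T=\int_T\Tr(\tau\nabla w)\,d\mu_T
\end{equation}
for all smooth $w:\RR^n\to\RR^n$, and such that $\int_T\|\tau\|_{HS}^2\,d\mu_T\le2\|\Cov(T)\|_{HS}^2$.
\end{lemma}

\textbf{Proof:} By \cite[Theorem 1.1]{BB} there is a smooth convex function $\Phi$ such that $\nabla\Phi:\RR^n\to T$ is a diffeomorphism and
\begin{equation}\label{MA}
\det\nabla^2\Phi=\Vol_n(T)\,e^{-\Phi}.
\end{equation}
Its Hessian is bounded, by \cite{K14}. The map $\nabla\Phi$ pushes the probability measure $d\nu=e^{-\Phi}dy$ forward to $\mu_T$. Define $\tau(\nabla\Phi(y))=\nabla^2\Phi(y)$. Integration by parts with respect to $\nu$ gives (\ref{stein}), and in particular $\int\nabla^2\Phi\,d\nu=\Cov(T)$.

Let subscripts denote derivatives, let $(\Phi^{ij})$ be the inverse of $\nabla^2\Phi$, and set
$$ \cL u=\sum_{i,j}\Phi^{ij}u_{ij},\qquad\Gamma(u,v)=\sum_{i,j}\Phi^{ij}u_iv_j,\qquad\Gamma(u)=\Gamma(u,u). $$
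By (\ref{MA}), the matrix $(e^{-\Phi}\Phi^{ij})$ is a constant multiple of the cofactor matrix of $\nabla^2\Phi$, whose rows are divergence-free. Hence $\int v\,\cL u\,d\nu=-\int\Gamma(u,v)\,d\nu$ when $u$ or $v$ has compact support.

We first construct cutoff functions. Note that $\cL\Phi=n$ and that $\Phi$ tends to infinity at infinity. If $\zeta\ge0$ is continuous and compactly supported in $\RR$, and $Z(r)=\int_r^\infty\zeta$, then
$$ \int\zeta(\Phi)\Gamma(\Phi)\,d\nu=n\int Z(\Phi)\,d\nu\le n\int_\RR\zeta. $$
Fix a smooth $\eta:\RR\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and put $\chi_r=\eta(\Phi/r)$. The last inequality shows that
$$ \int|\cL\chi_r|\,d\nu\le\frac nr\left(\sup|\eta'|+\int_\RR|\eta''|\right)\longrightarrow0\qquad(r\to\infty). $$
Thus, if $u$ is smooth and bounded and $\cL u$ is bounded from below, then by Fatou's lemma
\begin{equation}\label{fatou}
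\int\cL u\,d\nu\le\liminf_{r\to\infty}\int\chi_r\,\cL u\,d\nu=\liminf_{r\to\infty}\int u\,\cL\chi_r\,d\nu=0.
\end{equation}

Take $u=\|\nabla^2\Phi\|_{HS}^2$ and $G=\sum_{i,j}\Gamma(\Phi_{ij})$. Differentiating the logarithm of (\ref{MA}) twice gives
$$ \cL\Phi_{ij}=\sum_{a,b,c,d}\Phi^{ab}\Phi^{cd}\Phi_{aci}\Phi_{bdj}-\Phi_{ij}. $$
At a given point, use an orthonormal basis in which $\nabla^2\Phi$ is diagonal, with entries $a_i$. Then $G=\sum_{i,j,k}\Phi_{ijk}^2/a_k$, and
$$ \frac12\cL u=G+\sum_{i,j,k}\frac{a_i}{a_ja_k}\Phi_{ijk}^2-u\ge2G-u, $$
because $a_i/a_j+a_j/a_i\ge2$. By (\ref{fatou}), $\int G\,d\nu\le\frac12\int u\,d\nu$. The Brascamp-Lieb inequality \cite{BL} states that ${\rm Var}_\nu(v)\le\int\Gamma(v)\,d\nu$. Summing it over $v=\Phi_{ij}$, we get
$$ \int u\,d\nu-\|\Cov(T)\|_{HS}^2\le\int G\,d\nu\le\frac12\int u\,d\nu, $$
and the lemma follows. \qed

\begin{proposition}\label{prop_eig}
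Assume (\ref{hyp}), and let $\lambda_i$ be the eigenvalues of $\Cov(K)^{-1}\Cov(T)$. Then
$$ \sum_{i=1}^n\big(1-\lambda_i^{-1/2}\big)_+^2\le16\log R\qquad\text{and}\qquad\sum_{i=1}^n\big(1-\lambda_i^{1/2}\big)_+^2\le16\log R. $$
\end{proposition}

\textbf{Proof:} Fix arbitrary $\beta_1,\dots,\beta_n>0$. After translations and a common linear map, we may assume that both bodies are centered, with
$$ \Cov(T)={\rm diag}(\beta_i),\qquad\Cov(K)={\rm diag}(\beta_i/\lambda_i). $$
In this position, let $\nabla\varphi$ be the Brenier map from $T$ to $K$. For $\kappa>0$ and $z=(1-\kappa)/(1+\kappa)$,
$$ \log\frac{1+\kappa}{2\sqrt\kappa}=-\frac12\log(1-z^2)\ge\frac{z^2}2\ge\frac{(1-\kappa)_+^2}8. $$
Lemma \ref{lem_brenier} with $t=1/2$ therefore yields
\begin{equation}\label{pospart}
\int_T\|(Id-\nabla^2\varphi)_+\|_{HS}^2\,d\mu_T\le8\log R.
\end{equation}
Apply (\ref{stein}) to the gradients of mollifications of $\varphi$. These gradients are uniformly bounded, and the integrands on the right-hand side are non-negative. By Fatou's lemma,
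$$ \int_T\langle x,\nabla\varphi\rangle\,d\mu_T\ge\int_T\Tr(\tau\nabla^2\varphi)\,d\mu_T. $$
Also $\int|x|^2d\mu_T=\int\Tr\tau\,d\mu_T$. Since $\tau$ is positive-definite, Lemma \ref{lem_stein} and (\ref{pospart}) give
$$ \int_T\langle x,x-\nabla\varphi\rangle\,d\mu_T\le\int_T\Tr\big(\tau\,(Id-\nabla^2\varphi)_+\big)\,d\mu_T\le4\sqrt{\log R}\,\Big(\sum_i\beta_i^2\Big)^{1/2}. $$
On the other hand $\int(\partial_i\varphi)^2d\mu_T=\beta_i/\lambda_i$, and so $\int x_i\,\partial_i\varphi\,d\mu_T\le\beta_i\lambda_i^{-1/2}$ by the Cauchy-Schwarz inequality. Hence
$$ \sum_i\beta_i\big(1-\lambda_i^{-1/2}\big)\le4\sqrt{\log R}\,\Big(\sum_i\beta_i^2\Big)^{1/2}. $$
The $\lambda_i$ do not depend on the choice of the $\beta_i$. Letting $\beta_i\to(1-\lambda_i^{-1/2})_+$ proves the first inequality, and exchanging $K$ and $T$ proves the second. \qed

\textbf{Proof of Theorem \ref{thm_inertia}:} The left-hand side of (\ref{inertia}) equals $|\sum_i(\lambda_i-1)|/n$. We have $\lambda-1\le6(1-\lambda^{-1/2})$ for $1\le\lambda\le4$, and $1-\lambda\le2(1-\lambda^{1/2})$ for $0<\lambda\le1$. By Proposition \ref{prop_eig},
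\begin{equation}\label{smalleig}
\sum_{\lambda_i\le4}(\lambda_i-1)^2\le C\log R,\qquad\text{and hence}\qquad\sum_{\lambda_i\le4}|\lambda_i-1|\le C\sqrt{n\log R}.
\end{equation}
The same proposition shows that at most $64\log R$ eigenvalues exceed $4$. If there is such an eigenvalue, then $R\ge e^{1/64}$, and Corollary \ref{cor_top} gives
\begin{equation}\label{largeeig}
\sum_{\lambda_i>4}\lambda_i\le CR^4+CR^2\log R\le C(R^4-1).
\end{equation}
Adding (\ref{smalleig}) and (\ref{largeeig}) proves (\ref{inertia}). \qed

\textbf{Remark.} For isotropic $K$, the same two estimates give the dimension-free bound
$$ \|\Cov(T)-Id\|_{HS}\le C\big(\sqrt{\log R}+R^4-1\big). $$

\section{Transportation under a bound on the isoperimetric deficit}\label{sec_deficit}

For convex bodies $M,L\subset\RR^n$ define
$$ D(M,L)=\lim_{t\to0^+}\frac{\log R_t(M,L)}t\ge0,\qquad s(M)=\|\Cov(M)\|_{OP}^{1/2}. $$
The limit exists because $\Vol_n((1-t)M+tL)$ is a polynomial in $t$. It is a deficit in the anisotropic isoperimetric inequality for $M$ with Wulff shape $L$. The purpose of this section is to bound $W_p(\mu_M,\mu_L)$ in terms of $D(M,L)$ and $s(M)$. We first compare the scales of the two bodies.

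\begin{lemma}\label{lem_scale}
With $D=D(M,L)$, we have $s(M)\le Ce^Ds(L)$ and $s(L)\le C(1+D)s(M)$.
\end{lemma}

\textbf{Proof:} Apply Lemma \ref{lem_marg} to $M$, $L$ and the line spanned by a unit vector $\theta$, and let $t\to0^+$. We get $\rho-1-\log\rho\le D$, whence $e^{-1-D}\le\rho\le2(1+D)$. By (\ref{supdet}), $\rho^2$ is within a universal factor of $\langle\Cov(L)\theta,\theta\rangle/\langle\Cov(M)\theta,\theta\rangle$. Since $\theta$ is arbitrary, the lemma follows. \qed

Let $\psi_n$ be the least number such that
\begin{equation}\label{cheeger}
\int_M|u-m|\,d\mu_M\le\psi_n\,s(M)\int_M|\nabla u|\,d\mu_M
\end{equation}
for every convex body $M\subset\RR^n$ and every bounded, locally Lipschitz function $u$ on $M$ with median $m$. The KLS theorem \cite[Theorem 1.1]{BKL} states that the Poincar\'e constant of any log-concave probability measure $\mu$ is at most $C\|\Cov(\mu)\|_{OP}$. For log-concave measures the Poincar\'e and Cheeger inequalities are equivalent up to universal constants, by results of Buser and Ledoux (see \cite{M}). Hence
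\begin{equation}\label{KLS}
\sup_n\psi_n\le C.
\end{equation}
We keep $\psi_n$ in the estimates, so as to show exactly where (\ref{KLS}) enters. The following consequence of (\ref{cheeger}) is due to Bobkov and Houdr\'e \cite{BH}.

\begin{lemma}\label{lem_orlicz}
Let $M,u,m$ be as in (\ref{cheeger}), and put $a=\psi_ns(M)$. Let $N$ be an even, convex, $C^1$ function on $\RR$ with $N(0)=0$ and $rN'(r)\le2N(r)$. Then
$$ \int_MN(u-m)\,d\mu_M\le\int_MN(2a|\nabla u|)\,d\mu_M. $$
\end{lemma}

\textbf{Proof:} Assume that $m=0$. By convexity, for $r,z\ge0$,
$$ N'(r)z\le N(z)+rN'(r)-N(r)\le N(z)+N(r). $$
The function ${\rm sign}(u)N(u)$ has median zero, so by (\ref{cheeger}),
$$ \int N(u)\,d\mu_M\le\frac12\int N'(|u|)\cdot2a|\nabla u|\,d\mu_M\le\frac12\int\big[N(2a|\nabla u|)+N(u)\big]\,d\mu_M. $$
Since $N(u)$ is bounded, we may rearrange the terms. \qed

The next lemma adapts to our setting an argument of Cordero-Erausquin \cite{CE}.

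\begin{lemma}\label{lem_weak}
Let $M,L\subset\RR^n$ be centered convex bodies, let $F$ be the Brenier map from $M$ to $L$, and put $w(x)=|F(x)-x|/(6\psi_ns(M))$. Then
$$ \int_M\min\{w^2,w\}\,d\mu_M\le C_1D(M,L). $$
\end{lemma}

\textbf{Proof:} Let $N(r)=\sqrt{1+r^2}-1$. This function satisfies the assumptions of Lemma \ref{lem_orlicz}. Moreover, $r\mapsto N(\sqrt r)$ is concave and subadditive, and for $r>0$,
$$ \min\{r^2,r\}\le3N(r),\qquad N(r-1)\le C(r-1-\log r). $$
Write $v(x)=F(x)-x$ and $a=\psi_ns(M)$. Divide the inequality of Lemma \ref{lem_brenier} by $t$ and let $t\to0^+$. By Fatou's lemma,
\begin{equation}\label{gradv}
\int N(\|\nabla v\|_{HS})\,d\mu_M\le C\int\sum_i(\kappa_i-1-\log\kappa_i)\,d\mu_M\le CD(M,L).
\end{equation}
For $\xi\in\RR^n$, the function $u=\langle v,\xi\rangle/(2a)$ is bounded and smooth, and its mean is zero since both bodies are centered. If $m$ is its median, then $N(m)\le\int N(u-m)\,d\mu_M$ by Jensen's inequality. As $2N(u/2)\le N(u-m)+N(m)$, Lemma \ref{lem_orlicz} gives
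$$ \int N\left(\frac{\langle v,\xi\rangle}{4a}\right)d\mu_M\le\int N(u-m)\,d\mu_M\le\int N(|(\nabla v)\xi|)\,d\mu_M. $$
Now average over a standard Gaussian vector $\xi$. We have $\EE|\langle v,\xi\rangle|=\sqrt{2/\pi}\,|v|\ge2|v|/3$ and $\EE|(\nabla v)\xi|^2=\|\nabla v\|_{HS}^2$. Using the convexity of $N$ on the left and the concavity of $N(\sqrt{\,\cdot\,})$ on the right, we obtain $\int N(w)\,d\mu_M\le\int N(\|\nabla v\|_{HS})\,d\mu_M$. It remains to use (\ref{gradv}). \qed

Lemma \ref{lem_weak} does not bound even the second moment of $w$, so we shall use the Brenier map only where $w$ is not large. The following lemma bounds the cost of discarding the remaining points. Its proof is the comparison between $W_p$ and a negative Sobolev norm, as in Peyre \cite{P} and Ledoux \cite{Led}. We write $\mu|_A$ for the conditioning of $\mu$ to $A$.

\begin{lemma}\label{lem_cond}
Let $M\subset\RR^n$ be a convex body and let $A\subseteq M$ be a Borel set with $\mu_M(A)=1-\delta\ge1/2$. Then for $p\ge2$,
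$$ W_p(\mu_M,\mu_M|_A)\le2p\,\psi_ns(M)\,(2\delta)^{1/p}. $$
\end{lemma}

\textbf{Proof:} Write $\mu=\mu_M$, $q=p/(p-1)\in(1,2]$ and $B=2\psi_ns(M)(2\delta)^{1/p}$. The density $h=1_A/(1-\delta)$ satisfies $|h-1|\le1$ and $\int|h-1|\,d\mu=2\delta$. Hence $\|h-1\|_{L^p(\mu)}\le(2\delta)^{1/p}$. By H\"older's inequality and Lemma \ref{lem_orlicz} with $N(r)=|r|^q$, every Lipschitz function $u$ with median $m$ satisfies
\begin{equation}\label{dual}
\int u(h-1)\,d\mu=\int(u-m)(h-1)\,d\mu\le B\|\nabla u\|_{L^q(\mu)}.
\end{equation}
Given a bounded Lipschitz function $u_0$ on $\RR^n$, consider the Hopf-Lax semigroup
$$ u_t(x)=\inf_{y\in\RR^n}\left[u_0(y)+\frac{|x-y|^p}{p\,t^{p-1}}\right]. $$
It is Lipschitz in $(t,x)$, and $\partial_tu_t=-|\nabla u_t|^q/q$ almost everywhere. For $0\le t\le1$ put $h_t=(1-t)^p+(1-(1-t)^p)h$ and $z_t=(1-t)^{p-1}\|\nabla u_t\|_{L^q(\mu)}$. Since $h_t\ge(1-t)^p$ and $(p-1)q=p$, we deduce from (\ref{dual}) and Young's inequality that for almost every $t$,
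$$ \frac d{dt}\int u_th_t\,d\mu\le pBz_t-\frac{z_t^q}q\le\frac{(pB)^p}p. $$
Thus $\int u_1h\,d\mu-\int u_0\,d\mu\le(pB)^p/p$. By Kantorovich duality \cite{V}, the supremum of the left-hand side over $u_0$ is $W_p^p(\mu,\mu|_A)/p$. \qed

\begin{proposition}\label{prop_step}
Let $M,L\subset\RR^n$ be centered convex bodies, let $D=D(M,L)$ and let $p\ge2$. Then
$$ W_p(\mu_M,\mu_L)\le Cp\,\psi_n\,s(M)\,(1+D)\min\{1,D\}^{1/p}. $$
\end{proposition}

\textbf{Proof:} Let $F$ and $w$ be as in Lemma \ref{lem_weak}, and set $r=1+2C_1D$. Since $r\ge1$, we have $\min\{(w/r)^2,1\}\le\min\{w^2,w\}/r$. Therefore
$$ \eps:=\int_M\min\{(w/r)^2,1\}\,d\mu_M\le\frac{C_1D}{1+2C_1D}\le\min\{1/2,C_1D\}. $$
Let $A=\{w\le r\}$. Then $\mu_L(F(A))=\mu_M(A)\ge1-\eps$, and $F$ pushes $\mu_M|_A$ forward to $\mu_L|_{F(A)}$. On $A$ we have $(w/r)^p\le(w/r)^2$, and so
$$ W_p(\mu_M|_A,\mu_L|_{F(A)})\le6r\,\psi_ns(M)\,(2\eps)^{1/p}. $$
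Applying Lemma \ref{lem_cond} in each of the two bodies,
$$ W_p(\mu_M,\mu_M|_A)+W_p(\mu_L|_{F(A)},\mu_L)\le2p\,\psi_n\big(s(M)+s(L)\big)(2\eps)^{1/p}. $$
By Lemma \ref{lem_scale}, $s(L)\le C(1+D)s(M)$. The triangle inequality completes the proof. \qed

\section{Obtaining the Wasserstein estimate by interpolation}\label{sec_interp}

Proposition \ref{prop_step} cannot be applied to $K$ and $T$ directly, since the Brunn-Minkowski inequality bounds $D(K,T)$ from below, and not from above, in terms of $R_{1/2}(K,T)$. As in \cite{FMP2}, what we control are the two deficits of the middle body $(K+T)/2$. Applying the proposition once to each of them would lose a factor of $\log R$ for large $R$. We avoid this loss by subdividing the path from $K$ to $(K+T)/2$.

\medskip
\textbf{Proof of Theorem \ref{thm_wass}:} Let $K_t=(1-t)K+tT$, and let $\mu_t$ be the uniform probability measure on the centered translate of $K_t$. The function $\Lambda(t)=\log\Vol_n(K_t)$ is smooth and concave on $[0,1]$. Since $(1-\eps)K_t+\eps K_r=K_{t+\eps(r-t)}$,
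\begin{equation}\label{bregman}
D(K_t,K_r)=\Lambda(t)+(r-t)\Lambda'(t)-\Lambda(r).
\end{equation}
In particular, $D_0=D(K_{1/2},K)$ and $D_1=D(K_{1/2},T)$ satisfy
\begin{equation}\label{budget}
D_0+D_1=2\Lambda(1/2)-\Lambda(0)-\Lambda(1)\le2\log R.
\end{equation}
Abbreviate $Q=p\,\psi_n\min\{1,2\log R\}^{1/p}$.

\medskip
\textbf{Step 1:} We bound $W_p(\mu_0,\mu_{1/2})$. By (\ref{bregman}), the function
$$ d(t)=D(K_t,K)=\int_0^tz\,|\Lambda''(z)|\,dz $$
is continuous and non-decreasing, and for $0\le r\le t$,
$$ D(K_t,K_r)=\int_r^t(z-r)\,|\Lambda''(z)|\,dz\le d(t)-d(r). $$
Let $\ell=\lfloor D_0\rfloor+1$, and choose $0=t_0\le t_1\le\dots\le t_\ell=1/2$ with $d(t_j)=jD_0/\ell$. Then
$$ D(K_{t_j},K_{t_{j-1}})\le D_0/\ell\le\min\{1,2\log R\}. $$
Since $s(K)=1$, Lemma \ref{lem_scale} gives $s(K_{t_j})\le Ce^{d(t_j)}\le Ce^j$. Neither $D$ nor $s$ is affected by translations, so by Proposition \ref{prop_step},
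$$ W_p(\mu_0,\mu_{1/2})\le\sum_{j=1}^\ell W_p(\mu_{t_j},\mu_{t_{j-1}})\le CQ\sum_{j=1}^\ell e^j\le CQe^{D_0}. $$

\textbf{Step 2:} For the second half of the path one application of Proposition \ref{prop_step} is enough. Indeed, $s(K_{1/2})\le Ce^{D_0}$ by Lemma \ref{lem_scale}, and hence
$$ W_p(\mu_{1/2},\mu_1)\le CQe^{D_0}(1+D_1)\le CQe^{D_0+D_1}. $$
Adding the two estimates and using (\ref{budget}), we arrive at
\begin{equation}\label{withpsi}
W_p(\mu_K,\mu_T)\le C\,\psi_n\,p\,R^2\min\{1,\log R\}^{1/p}.
\end{equation}
Now (\ref{wass}) follows from (\ref{KLS}). \qed

\textbf{Remark.} The KLS theorem was used only in the last line. With Klartag's earlier bound $\psi_n\le C\sqrt{\log(n+1)}$ from \cite{K23}, inequality (\ref{withpsi}) already gives for all convex bodies a better dependence on $n$ than the one obtained in \cite{EK} for unconditional bodies.

\begin{corollary}\label{cor_PL}
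Let $f,g$ be log-concave probability densities on $\RR^n$ with barycenters at the origin, with $f$ isotropic. Put $H(x)=\sup_y\sqrt{f(x+y)g(x-y)}$ and assume that $\int H\le R$. Then the measures $\mu_f,\mu_g$ with these densities satisfy
$$ W_p(\mu_f,\mu_g)\le C\,p\,R^2\min\{1,\log R\}^{1/p}\qquad(p\ge2). $$
\end{corollary}

\textbf{Proof:} For a large integer $m$, let $K_m(f)$ be the interior of
$$ \left\{(x,z)\in\RR^n\times\RR^m\,;\,|z|<1+\tfrac1m\log f(x)\right\}. $$
This is a convex body. Its marginal on $\RR^n$ has density proportional to $f_m=(1+\frac1m\log f)_+^m$. Note that $f_m\le f$ and $f_m\to f$ pointwise. The Minkowski average of $K_m(f)$ and $K_m(g)$ is contained in $K_m(H)$, and so
\begin{equation}\label{lift}
R_{1/2}(K_m(f),K_m(g))\le\frac{\int H}{\sqrt{\int f_m\int g_m}}\longrightarrow\int H.
\end{equation}
The barycenters of both bodies tend to zero. By the rotational symmetry in $z$, the centered translate of $K_m(f)$ is made isotropic by a map $(x,z)\mapsto(A_mx,c_mz)$ with $A_m\to Id$. Center both bodies, apply this map to both, and use Theorem \ref{thm_wass} in $\RR^{n+m}$. The marginals on $\RR^n$ of the resulting bodies converge weakly to $\mu_f$ and $\mu_g$. The corollary follows, since $W_p$ does not increase under projections and is weakly lower semi-continuous. \qed

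\section{The convex hull of the union}\label{sec_hull}

Write $h_K(\theta)=\sup_{x\in K}\langle x,\theta\rangle$ for the support function of $K$. The centered logarithmic Brunn-Minkowski inequality of Liu, Sun and Xiong \cite{LSX} is needed only with equal weights:

\begin{theorem}[\cite{LSX}]\label{thm_logBM}
Let $K,T\subset\RR^n$ be centered convex bodies, and let
$$ G=\left\{x\in\RR^n\,;\,\langle x,\theta\rangle\le\sqrt{h_K(\theta)h_T(\theta)}\ \text{ for all }\theta\in S^{n-1}\right\}. $$
Then $\Vol_n(G)\ge\sqrt{\Vol_n(K)\Vol_n(T)}$.
\end{theorem}

To obtain stability from this theorem, we keep track of the gap between the geometric and the arithmetic means of $h_K$ and $h_T$.

\medskip
\textbf{Proof of Theorem \ref{thm_hull}:} Let $M=(K+T)/2$, and abbreviate $v_B=\Vol_n(B)^{1/n}$. Let $\omega$ be the surface area measure of $M$ on $S^{n-1}$, divided by $nv_M^{n-1}$. Minkowski's first inequality \cite[Section 7.2]{Sch} states that
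$$ \int h_B\,d\omega\ge v_B $$
for every convex body $B$, with equality for $B=M$. Since $h_G\le\sqrt{h_Kh_T}$ and $M\subseteq L$, this inequality and Theorem \ref{thm_logBM} give
$$ \int\sqrt{h_Kh_T}\,d\omega\ge\sqrt{v_Kv_T},\qquad\int(h_L-h_M)\,d\omega\ge v_L-v_M\ge0. $$
We have $h_M=(h_K+h_T)/2$ and $h_L=\max\{h_K,h_T\}$, and hence
$$ h_M^2=h_Kh_T+(h_L-h_M)^2. $$
In other words, $h_M$ is the length of the planar vector $(\sqrt{h_Kh_T},\,h_L-h_M)$. Integrating against $\omega$ and using the triangle inequality in $\RR^2$,
$$ v_M^2\ge v_Kv_T+(v_L-v_M)^2. $$
This is the same as $2v_M\ge v_L+v_Kv_T/v_L$, which is (\ref{hull}).

Suppose now that $v_K=v_T=1$ and that (\ref{hyp}) holds. Then
$$ R^{1/n}\ge v_M\ge\cosh(\log v_L)\ge1+\frac{\log^2\Vol_n(L)}{2n^2}. $$
Put $\alpha=\Vol_n(K\triangle T)\in[0,2]$. Since $\Vol_n(L)\ge\Vol_n(K\cup T)=1+\alpha/2\ge2^{\alpha/2}$, we obtain (\ref{symdiff}) with the constant $8/\log^22<17$. \qed

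\textbf{Remark.} For bodies of arbitrary volumes, let $K',T'$ be their centered homothets of volume one, and let $\sigma\ge1$ be the ratio of the larger volume to the smaller. The concavity of $t\mapsto\Vol_n((1-t)K'+tT')^{1/n}$ turns (\ref{symdiff}) into the form used in \cite{FMP1,FMP2}:
$$ \Vol_n(K+T)^{1/n}\ge\left(\Vol_n(K)^{1/n}+\Vol_n(T)^{1/n}\right)\left(1+\frac{\Vol_n(K'\triangle T')^2}{17\,n^2\,\sigma^{1/n}}\right). $$

\section{Extremal examples}\label{sec_examples}

It remains to verify the claims of optimality in the three theorems. Fix $R>1$.

\medskip
\textbf{A dilation.} Let $K$ be isotropic and let $T=aK$, where $\log a=\sqrt{8(\log R)/n}$. Then $R_{1/2}(K,T)=\cosh^n(\frac12\log a)\le R$. The left-hand side of (\ref{inertia}) equals $a^2-1\ge\sqrt{32(\log R)/n}$.

\medskip
\textbf{A stretched cube.} Let $K$ be the isotropic cube, and obtain $T$ by multiplying the first coordinate by $a=(R+\sqrt{R^2-1})^2\ge R^2$. Then $R_{1/2}(K,T)=(1+a)/(2\sqrt a)=R$. The left-hand side of (\ref{inertia}) equals $(a^2-1)/n\ge(R^4-1)/n$. Together with the previous example, this shows that Theorem \ref{thm_inertia} is optimal. Comparing the second moments of the first coordinate, we also get
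$$ W_2(\mu_K,\mu_T)\ge a-1\ge2R\sqrt{R^2-1}\ge cR^2\min\{1,\log R\}^{1/2}. $$
Thus (\ref{wass}) is optimal for $p=2$ in every dimension.

\medskip
\textbf{Cones.} To treat all $p\ge2$, it suffices to find densities $f,g$ on $\RR$ as in Corollary \ref{cor_PL} with $\int H<R$ and
\begin{equation}\label{lower}
W_p(\mu_f,\mu_g)\ge c\,p\,R^2\min\{1,\log R\}^{1/p}.
\end{equation}
Indeed, by (\ref{lift}) and lower semi-continuity, the bodies built in the proof of the corollary then satisfy (\ref{hyp}) for large $m$, and their distance is at least half the right-hand side of (\ref{lower}). Let $Z$ be a standard exponential random variable, and let $f$ be the density of $Z-1$. For $b\ge0$,
\begin{equation}\label{tail}
\EE(Z-b)_+^p=e^{-b}\,\EE Z^p\ge e^{-b}(p/e)^p.
\end{equation}
If $R\ge2$, let $g$ be the density of $a(Z-1)$ with $a=R^2/2$. Then $\int H=\sqrt a<R$, and by (\ref{tail}),
$$ W_p(\mu_f,\mu_g)\ge(a-1)\big(\EE|Z-1|^p\big)^{1/p}\ge cpR^2. $$
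If $R<2$, define $b$ by $e^{-b}=(R-1)/10$, and let $g$ be the centered translate of the density of $Z$ conditioned on $Z\le b$. A translate of $g$ is at most $f/(1-e^{-b})$, so $\int H\le(1-e^{-b})^{-1/2}<R$. Since $g$ vanishes on $(b,\infty)$,
$$ W_p(\mu_f,\mu_g)\ge\big(\EE(Z-1-b)_+^p\big)^{1/p}\ge cp\,(R-1)^{1/p}. $$
In both cases (\ref{lower}) holds, and so Theorem \ref{thm_wass} is optimal.

\medskip
\textbf{A box.} This example is standard; compare \cite{H}. Let $n\ge2$ and $k=\lfloor n/2\rfloor$, and let $K$ be the unit cube. Let $T$ be the box with $k$ sides of length $e^\eps$, with $k$ sides of length $e^{-\eps}$, and with one side of length $1$ if $n$ is odd. As $\eps\to0$,
$$ R_{1/2}(K,T)^{1/n}-1\le\cosh(\eps/2)-1\sim\eps^2/8, $$
while $\Vol_n(K\triangle(T+x))\ge2(1-e^{-k\eps})\sim2k\eps$ for every $x\in\RR^n$. Hence the constant $17n^2$ in (\ref{symdiff}) cannot be replaced by any number smaller than $32k^2\ge8(n-1)^2$.

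\end{document}
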